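\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PGaL}{\operatorname{P\Gamma L}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\tr}{\operatorname{tr}}

\title[$\SL_2(16)$ as a regular Galois group over $\Q$]{The linear group $\SL_2(16)$ as a regular Galois group over $\Q$}
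\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 12F12; Secondary 11G05, 14H30, 20G40}
\keywords{regular inverse Galois problem, linear group, elliptic surface, conic, monodromy}

\begin{document}

\begin{abstract}
We construct a regular Galois extension of $\Q(t)$ whose group is the simple group $\SL_2(16)$, of order $4080$. To our knowledge this was the smallest simple group without such an extension. We obtain the same result for $\SL_2(32)$, for $\SL_2(64)$, for the transitive group 17T7, for $\PSL_2(p^4)$ with $p\equiv\pm2\pmod 5$, and for $\PSL_2(p^6)$ with $p\equiv\pm2,\pm10\pmod{21}$.
\end{abstract}

\maketitle

\section{Introduction}

A finite group is \emph{regular over $\Q$} if it is the Galois group of an extension of $\Q(t)$ which contains no algebraic numbers other than the rational ones. The regular inverse Galois problem asks whether all finite groups have this property. A regular group occurs infinitely often as a Galois group over every number field, which is much more than a single realization over $\Q$ provides. All sporadic groups are now known to be Galois groups over $\Q$, the last one, $M_{23}$, by a regular realization \cite{M23}. Among the groups $\PSL_2(q)$, however, the regular problem has stopped at a very small group. The nine nonabelian simple groups of order less than $4080$ are regular over $\Q$ \cite{MM}. The next one is $\SL_2(16)$. It was realized over $\Q$ by Mestre, and with an explicit polynomial by Bosman, who records its regularity as an open question \cite[\S1]{Bosman}. We answer this question.

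Our result is Theorem~\ref{thm:main}. It states that $\PSL_2(q)$ is regular over $\Q$ for
\begin{gather*}
q=16,\ 32,\ 64,\\
q=p^4\ \text{ with }p\equiv\pm2\pmod 5,\qquad q=p^6\ \text{ with }p\equiv\pm2,\pm10\pmod{21},
\end{gather*}
where $p$ is a prime. Together with earlier work this settles the regular problem for all the simple groups $\PSL_2(q)$ with $q<125$, except $\PSL_2(27)$.

Let $\varphi$ denote the Frobenius automorphism $x\mapsto x^p$ of a finite field. The automorphism group of $\SL_2(16)$ is $\SL_2(16)\rtimes\langle\varphi\rangle$, and it contains the intermediate group
\[
G_2=\SL_2(16)\rtimes\langle\varphi^2\rangle
\]
of order $8160$. In the tables of transitive groups of degree $17$ this is 17T7, which was first realized over $\Q$ in \cite{17T7}. We show that it is regular too.

\subsection*{The idea}
We present the proof in two steps, as in Shaska's realization of $U_3(4)$ \cite{Shaska}. There the simple group is not constructed directly. One first realizes its extension by the square of a field automorphism. The subfield fixed by the simple group belongs to a conic, the correct twist of this conic is found from the action of the Galois group at degenerate covers, and a rational point on the conic finishes the proof. For $\SL_2(16)$ our two steps are
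\[
G_2\text{ over }\Q(s),\qquad\text{then}\qquad\SL_2(16)\text{ over }\Q(s)\bigl(\sqrt{3(4s+3)}\bigr)=\Q(t).
\]
In \cite{Shaska} the first step rests on a Hurwitz curve which is determined by computer. Here it comes from the cohomology of a curve with coefficients in a character, and no machine computation is needed.

\subsection*{The surface}
Let $E$ be the quotient of an elliptic curve by a rational point of order five. It has an unramified cyclic cover of degree five. A point $R$ of $E$ gives in addition a cyclic cover of degree three, branched at $\pm3R$. The two covers define a character $\chi$ of order $15$ of the fundamental group of $E\setminus\{\pm3R\}$, and we let it take its values in $\F_{16}^\times$. The first cohomology group with coefficients in $\chi$ is a plane over $\F_{16}$. As $R$ moves on $E$, the monodromy on this plane is the whole group $\SL_2(16)$, which we see from three Dehn twists.

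The pairs $(E,\pm R)$ form a rational surface. Its fundamental group does not fix $\chi$, because it may exchange $R$ with $-R$ and may invert the cube roots of unity. This produces the semilinear elements of $G_2$. They disappear on a double cover, namely the quadratic twist by $-3$ of the family of the curves $E$. The conic above is a curve on this twisted surface. Characters of order $20$ and $21$ give the other groups, except $\SL_2(32)$. For that group we use an unramified character of order $11$ on a curve of genus two, and the part of the conic is played by the Klein cubic threefold.

\subsection*{The two proofs}
For $q=p^4$, and so for $\SL_2(16)$, we give two ways to pass from the surface to the line. The first restricts the representation to a conic, and it applies to $q=p^6$ as well. The second shows that a cyclic cover of the twisted surface is rational over $\Q$. Both depend on Theorem~\ref{thm:surface}. Neither gives an explicit polynomial.

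\subsection*{Related work}
The groups $\PSL_2(p)$ and $\PSL_2(p^2)$ are regular over $\Q$ if one of $2$, $3$, $5$, $7$ is a nonsquare modulo $p$. This begins with Shih's twisting of modular curves \cite{Shih}; the later contributions are listed in \cite[\S1.3]{Zywina}. Further groups $\PSL_2(p^2)$ are realized over $\Q$ in \cite{DG}, and $\SL_2(8)$ is regular \cite{MM}. For larger exponents, modular forms give realizations over $\Q$ of many groups $\SL_2(2^f)$ \cite{Wiese}, and of $\PSL_2(p^f)$, for each $f$, for a set of primes of positive density \cite{DW}. These are single number fields and not families. We know of no earlier regular realization over $\Q$ of a group $\PSL_2(p^f)$ with $f\ge4$.

The construction nearest to ours is that of Mestre \cite{Mestre}, who obtains real multiplication, and regular realizations of $\PSL_2(p^2)$, from an isogeny of elliptic curves and a branched double cover. Ellenberg \cite{Ellenberg} studies more general dihedral covers. A quadratic character is trivial in characteristic two, and our replacement of it by a cubic character is what leads to the twisted surface. The action of braids on twisted cohomology is used in inverse Galois theory in \cite{DeWe}. Over $\C$, our local systems belong to the Riemann--Wirtinger integrals \cite{MW} and to Prym representations \cite{Looijenga}. The case $q=32$ relies on a theorem of Gross and Popescu \cite{GP}.

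\subsection*{Organization}
Section~\ref{sec:prelim} contains the topological calculation. The representation on the surface is constructed in Section~\ref{sec:surface} and restricted to conics in Section~\ref{sec:conic}. Section~\ref{sec:32} deals with $\SL_2(32)$, and Section~\ref{sec:main} assembles the results. Section~\ref{sec:three} explains why rigid triples cannot give the groups $\SL_2(2^f)$ with $f\ge4$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Characters and projective representations}\label{sec:proj}

Let $\pi$ be a finitely generated group or the profinite completion of one. Let $k$ be a finite field of characteristic $p$, and $\chi\colon\pi\to k^\times$ a character whose values generate $k$. We write $H(\chi)=H^1(\pi,k_\chi)$ for the space of maps $\xi\colon\pi\to k$ with
\[
\xi(gh)=\xi(g)+\chi(g)\xi(h),
\]
modulo the multiples of $g\mapsto1-\chi(g)$. This space is the same for a group and for its profinite completion. In all our cases it has dimension two.

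Let $\theta$ be an automorphism of $\pi$ with $\chi\circ\theta=\chi^{p^i}$. Then $\xi\mapsto\varphi^i\circ\xi\circ\theta^{-1}$ is a $\varphi^i$-semilinear automorphism of $H(\chi)$. Inner automorphisms act by scalars, since
\[
\xi(ghg^{-1})=\chi(g)\xi(h)+(1-\chi(h))\xi(g).
\]
So the subgroup $\Out_\chi(\pi)$ of $\Out(\pi)$ formed by the classes of these $\theta$ has a representation
\[
\rho_\chi\colon\Out_\chi(\pi)\to\PGaL(H(\chi)),
\]
which sends the stabilizer of $\chi$ to $\PGL(H(\chi))$.

Let $S$ be a smooth geometrically connected variety over $\Q$, and let $U\to S$ be the complement of a finite \'etale divisor in a smooth proper family of curves. The \'etale fundamental group $\pi_1(S)$ acts by outer automorphisms on the fundamental group of a geometric fiber \cite[Exp.~XIII]{SGA1}. Loops in $S(\C)$ act through their mapping classes, and an automorphism of $U$ over $S$ commutes with the action.

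We use the following standard criterion. Suppose that the function field of $S$ is purely transcendental over $\Q$, and that a homomorphism from $\pi_1(S)$ to a finite group $G$ is surjective on $\pi_1(S_{\overline\Q})$. Then $G$ is regular over $\Q$. For the reduction from several variables to one, see \cite[\S16.2]{FJ}.

\subsection{The torus with two punctures}\label{sec:torus}

Let $\pi$ be the fundamental group of a torus with two punctures $P$ and $P'$. It is free on a \emph{standard system} $a,b,c$. Here $a$ and $b$ are simple loops which generate the homology of the closed torus, $c$ goes around $P$, the commutator
\[
z=a^{-1}bab^{-1}
\]
is a simple loop which encloses both punctures, and $c^{-1}z$ goes around $P'$. Define two automorphisms by
\[
T\colon(a,b,c)\mapsto(a,\ b,\ zcz^{-1}),\qquad V\colon(a,b,c)\mapsto(a,\ acba^{-1},\ c).
\]
Both preserve the conjugacy classes of $c$ and of $c^{-1}z$, so they are induced by mapping classes which fix the punctures. The first is a Dehn twist about $z$, and the second pushes $P$ along a loop parallel to $a$. Put $T_j=V^jTV^{-j}$. It is a Dehn twist about another curve enclosing both punctures. It acts trivially on homology, so it fixes every character.

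\begin{lemma}\label{lem:traces}
Let $\chi(a)=\alpha$, $\chi(b)=\beta$ and $\chi(c)=\omega\ne1$. Then $H(\chi)$ has dimension two. The map $t_j\colon\xi\mapsto\xi\circ T_j$ is unipotent, and $t_0\ne1$ unless $\alpha=\beta=1$. With
\[
\lambda=(\alpha-2+\alpha^{-1})(\omega-2+\omega^{-1})
\]
one has
\[
\tr(t_0t_1)=\tr(t_1t_2)=2-\lambda,\qquad\tr(t_0t_2)=2-\lambda\,\bigl(\alpha\omega+2+(\alpha\omega)^{-1}\bigr).
\]
\end{lemma}

\begin{proof}
Since $\omega\ne1$, each class in $H(\chi)$ has a unique representative with $\xi(c)=0$. We identify the class with the vector $(\xi(a),\xi(b))\in k^2$, which is arbitrary because $\pi$ is free. Put $w_0=(\alpha-1,\beta-1)$. The cocycle rule gives
\[
\xi(z)=\alpha^{-1}\bigl((\beta-1)\xi(a)-(\alpha-1)\xi(b)\bigr)=\alpha^{-1}\det(\xi,w_0).
\]
We have $(\xi\circ T)(c)=(1-\omega)\xi(z)$. After subtracting the coboundary $(1-\chi)\,\xi(z)$ we find
\begin{equation}\label{eq:t0}
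t_0(\xi)=\xi+\alpha^{-1}\det(\xi,w_0)\,w_0 .
\end{equation}

The character $\chi\circ V$ has the values $\alpha,\omega\beta,\omega$ on $a,b,c$. The map $M\colon H(\chi)\to H(\chi\circ V)$, $\xi\mapsto\xi\circ V$, is
\[
M(\xi_1,\xi_2)=\bigl(\xi_1,\ (1-\omega\beta)\xi_1+\alpha\omega\xi_2\bigr).
\]
It has determinant $\alpha\omega$, it multiplies $(0,1)$ by $\alpha\omega$, and
\[
M\bigl(w_0+(0,1-\omega^{-1})\bigr)=(\alpha-1,\ \omega\beta-1).
\]
The last vector is the vector $w_0$ of the character $\chi\circ V$. We apply \eqref{eq:t0} to $\chi\circ V^j$ and transport it back to $H(\chi)$. This gives
\[
t_j(\xi)=\xi+c_j\det(\xi,w_j)\,w_j,\qquad c_j=\alpha^{-1}(\alpha\omega)^j,
\]
where
\[
w_1=w_0+(0,1-\omega^{-1}),\qquad w_2=w_1+(\alpha\omega)^{-1}(0,1-\omega^{-1}).
\]
For maps of this form $\tr(t_it_j)=2-c_ic_j\det(w_i,w_j)^2$. Put $d=(\alpha-1)(1-\omega^{-1})$. The determinants for $(i,j)=(0,1)$, $(1,2)$, $(0,2)$ are $d$, $d/(\alpha\omega)$ and $d\,(1+(\alpha\omega)^{-1})$. Since $\alpha^{-1}\omega d^2=\lambda$, the formulas follow.
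\end{proof}

\begin{lemma}\label{lem:generation}
In Lemma~\ref{lem:traces} assume that $\alpha\ne1$, and put $k_0=\F_p(\lambda)$. If $p$ is odd, assume that $|k_0|\ne9$. If $p=2$, assume that $\alpha\ne\omega^{\pm1}$. Then the subgroup $\Gamma=\langle t_0,t_1,t_2\rangle$ of $\SL(H(\chi))$ contains a subgroup isomorphic to $\SL_2(k_0)$.
\end{lemma}

\begin{proof}
Since $\lambda\ne0$, the vectors $w_0$ and $w_1$ are independent. In a basis of suitable multiples of them, $t_0$ and $t_1$ have the matrices $\bigl(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\bigr)$ and $\bigl(\begin{smallmatrix}1&0\\-\lambda&1\end{smallmatrix}\bigr)$. For odd $p$ and $|k_0|\ne9$ these generate $\SL_2(k_0)$, by a theorem of Dickson \cite[Ch.~2, Thm.~8.4]{Gorenstein}.

Let $p=2$. The group $\Gamma$ is absolutely irreducible. By Dickson's list of subgroups \cite[II.8.27]{Huppert}, it is either dihedral of order $2n$ with $n$ odd, or conjugate to $\SL_2(k_1)$ for a finite field $k_1$. In the second case $k_1$ contains $\tr(t_0t_1)=\lambda$, and we are done.

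Suppose that $\Gamma$ is dihedral. The $t_j$ are involutions, so $t_0t_1$ and $t_1t_2$ lie in the cyclic subgroup of order $n$, which is diagonalizable. They have the same trace $\lambda$, so they are equal or inverse to each other. Hence their product $t_0t_2$ has trace $\lambda^2$ or $0$. By Lemma~\ref{lem:traces} the element $\mu=\alpha\omega+(\alpha\omega)^{-1}$ is then $\lambda$ or $0$. But $\lambda=\mu+\alpha\omega^{-1}+\alpha^{-1}\omega$ in characteristic two. So $\alpha=\omega$ or $\alpha=\omega^{-1}$, which was excluded.
\end{proof}

We recall the point-pushing subgroup \cite[\S4.2]{FM}. Let $\Pi$ be the fundamental group of the torus with only $P'$ removed, based at $P$. Moving $P$ along loops embeds $\Pi$ as a normal subgroup in the mapping class group which fixes both punctures. The push along $\gamma$ sends a homology class $h$ to $h\pm\langle h,\gamma\rangle c$, where $\langle\ ,\ \rangle$ is the intersection number on the closed torus. The push along a small loop around $P'$ is $T^{\pm1}$. Thus the commutator subgroup $[\Pi,\Pi]$ is generated by the twists $T$ of standard systems, and it contains all of them.

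\section{The twisted elliptic surface}\label{sec:surface}

\subsection{The curves and the character}\label{sec:character}

We fix a row of Table~\ref{tab:cases} and a prime $p$ allowed in it, and we put $q=p^f$ and $G=\PSL_2(q)$.

\begin{table}[ht]
\centering
\begin{tabular}{@{}cccccl@{}}
\toprule
$m=eN$ & $N$ & $e$ & $\delta$ & $f$ & primes $p$\\
\midrule
$15$ & $5$ & $3$ & $-3$ & $4$ & $p\equiv\pm2,\pm7\pmod{15}$\\
$20$ & $5$ & $4$ & $-1$ & $4$ & $p\equiv\pm3,\pm7\pmod{20}$\\
$21$ & $7$ & $3$ & $-3$ & $6$ & $p\equiv\pm2,\pm10\pmod{21}$\\
\bottomrule
\end{tabular}
\medskip
\caption{The three cases. In each of them $\Q(\mu_e)=\Q(\sqrt\delta)$.}\label{tab:cases}
\end{table}

In each row $(\Z/m)^\times$ has exponent $f$, and $(\Z/m)^\times/\{\pm1\}$ is cyclic of order $f$ and generated by $p$. Hence $m$ divides $q-1$, and
\begin{equation}\label{eq:field}
\F_q=\F_p(\zeta+\zeta^{-1})\qquad\text{for every }\zeta\in\F_q^\times\text{ of order }m .
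\end{equation}

Let $E'$ be the curve $y^2+(1-C)xy-By=x^3-Bx^2$ in Tate normal form, where
\[
(B,C)=(s,s)\ \text{ for }N=5,\qquad(B,C)=(s^3-s^2,\ s^2-s)\ \text{ for }N=7 .
\]
The point $(0,0)$ has order $N$ \cite{Kubert}. The discriminants are
\[
s^5(s^2-11s-1)\qquad\text{and}\qquad s^7(s-1)^7(s^3-8s^2+5s+1),
\]
and we let $\BB$ be the open subset of the affine $s$-line on which the discriminant is nonzero. Completing the square, we write
\begin{equation}\label{eq:F}
E'\colon\quad Y^2=F(x)=\bigl((1-C)x-B\bigr)^2+4x^2(x-B).
\end{equation}
Let $\nu\colon E'\to E$ be the isogeny over $\BB$ with kernel $\langle(0,0)\rangle$. Write $E$ as $Y^2=g(x)$ with $g$ cubic, and let $E^\delta\colon\delta Y^2=g(x)$ be its twist. We consider the smooth surfaces
\[
S=E^\delta\setminus E^\delta[2e],\qquad S_0=S/\{\pm1\}=\bigl(E\setminus E[2e]\bigr)/\{\pm1\}
\]
over $\Q$. The map $S\to S_0$ is an \'etale double cover.

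A geometric point of $S_0$ is a curve $E_s$ with a pair of points $\pm R$. Put $P=eR$, so that $P\ne-P$. The curves $E_s\setminus\{P,-P\}$ are the fibers of a family $U\to S_0$ as in Section~\ref{sec:proj}. Let $\pi$ be the fundamental group of its geometric generic fiber. We define two characters of $\pi$.

The isogeny $\nu$ is a Galois cover with the constant group $\Z/N$. It gives a surjection $\chi_N\colon\pi\to\Z/N$ which is trivial on the loops around the punctures.

The divisor
\[
(P)-(-P)-e\,(R)+e\,(-R)
\]
has degree zero and sum zero, so it is the divisor of a function $g_R$. The cover obtained by extracting an $e$-th root of $g_R$ is totally ramified at $\pm P$ and unramified elsewhere. It gives a character $\psi_R\colon\pi\to\mu_e$ whose value on a loop around $P$ has order $e$. Up to a constant $g_{-R}=g_R^{-1}$, so $\psi_{-R}=\psi_R^{-1}$.

We embed $\Z/N$ and $\mu_e$ in $\F_q^\times$ and put
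\[
\chi=\chi_N\,\psi_R .
\]
This character has order $m$, and $H(\chi)$ is a plane over $\F_q$ by Lemma~\ref{lem:traces}.

\begin{lemma}\label{lem:rho}
There is a homomorphism $\rho\colon\pi_1(S_0)\to\PGaL_2(q)$ with the following properties. On $\pi_1(S)$ it is the outer action on $\pi$ followed by $\rho_\chi$, and takes its values in $\PGL_2(q)$. The elements outside $\pi_1(S)$ act $\varphi^{f/2}$-semilinearly.
\end{lemma}

\begin{proof}
The group $\pi_1(S_0)$ is a quotient of the absolute Galois group of $\Q(S_0)$. An element $\sigma$ of it sends $R$ to $\varepsilon R$ and raises the elements of $\mu_e$ to the power $\kappa$, with $\varepsilon,\kappa\in\{\pm1\}$. It fixes $\chi_N$, because $\nu$ and its group of deck transformations are defined over $\Q(s)$. It carries the cover given by $g_R$ to the cover given by $g_{\varepsilon R}$, and it changes the identification of the deck group with $\mu_e$ by $\kappa$. So it carries $\psi_R$ to $\psi_R^{\varepsilon\kappa}$.

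The field $\Q(S)$ is generated over $\Q(S_0)$ by $Y(R)/\sqrt\delta$, and $\sigma$ multiplies this element by $\varepsilon\kappa$. Hence $\sigma$ fixes $\chi$ if $\sigma\in\pi_1(S)$. Otherwise it carries $\chi$ to $\chi^u$, where $u\equiv1\pmod N$ and $u\equiv-1\pmod e$. The class of $u$ has order two in the cyclic group $(\Z/m)^\times/\{\pm1\}$, so $u\equiv\pm p^{f/2}\pmod m$.

If the sign is $+$, the outer action lands in $\Out_\chi(\pi)$, and we compose it with $\rho_\chi$. If the sign is $-$, we use the involution $\iota=-1$ of $U$ over $S_0$. It inverts $\chi_N$, and it inverts $\psi_R$ because it changes the sign of the divisor of $g_R$. It commutes with the outer action. We multiply the action of each $\sigma\notin\pi_1(S)$ by $\iota$. The result is again a homomorphism, now with values in $\Out_\chi(\pi)$, and we compose it with $\rho_\chi$.
\end{proof}

\subsection{The image}

Let $G_2=\rho(\pi_1(S_0))$. For $s\in\BB(\C)$ the fiber $S_s(\C)$ is a torus with $4e^2$ points removed. Let $\Lambda_s$ be the normal subgroup of its fundamental group generated by the loops around these points.

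\begin{theorem}[The surface]\label{thm:surface}
With this notation:
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $s\in\BB(\C)$, both $\Lambda_s$ and $\pi_1(S_s(\C))$ have the image $G$ under $\rho$.
\item One has $\rho(\pi_1(S))=G$.
\item The group $G_2$ contains $G$ with index two. If $p=2$, then $G_2=\SL_2(q)\rtimes\langle\varphi^{f/2}\rangle$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) \emph{The fibers.} Identify $S_s$ with $E_s\setminus E_s[2e]$. Translation by $P$ identifies $E_s\setminus\{P,-P\}$ with $E_s\setminus\{2P,0\}$, and $R\mapsto2P=2eR$ is a covering map $S_s\to E_s\setminus\{0\}$. So $\pi_1(S_s(\C))$ acts on $\pi$ through the point-pushing group $\Pi$. It is the subgroup of $\Pi$ generated by $[\Pi,\Pi]$ and the powers $\gamma^{2e}$, and $\Lambda_s$ is $[\Pi,\Pi]$.

The group $[\Pi,\Pi]$ is generated by twists $T$, which act unipotently by Lemma~\ref{lem:traces}. For $\gamma\in\Pi$ the push along $\gamma^e$ fixes $\chi$, because $\chi(c)$ has order $e$. So $\gamma^{2e}$ acts by the square of an element of $\PGL_2(q)$. Thus the image of $\pi_1(S_s(\C))$ lies in $G$.

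Choose a standard system with $\chi_N(a)\ne1$. A push along a loop parallel to $b$ multiplies $\psi_R(a)$ by $\psi_R(c)^{\pm1}$ and does not change $\chi_N(a)$. So we may assume that $\psi_R(a)$ has order $e$, and then $\alpha=\chi(a)$ has order $m$. The element $\omega=\chi(c)$ has order $e$, so $\alpha\ne\omega^{\pm1}$. Moreover $\omega-2+\omega^{-1}$ is $-3$ or $-2$, a nonzero element of $\F_p$. By \eqref{eq:field} we have $\F_p(\lambda)=\F_q$, and $q\ne9$. Lemma~\ref{lem:generation} now shows that $t_0,t_1,t_2$ generate $\SL_2(q)$. The twists $T_j$ lie in $\Lambda_s$, and (i) follows.

(ii) \emph{The Galois action at the boundary.} For $p=2$ there is nothing to add to (i), since $\PGL_2(q)=G$. Let $p$ be odd, and let
\[
\eta\colon\pi_1(S)\to\PGL_2(q)/G
\]
be the quadratic character induced by $\rho$. Put $K=\Q(s)$. The fundamental group of the generic fiber $S_K$ maps onto $\pi_1(S)$. By (i), applied to a transcendental value of $s$, the character $\eta$ is trivial on $\pi_1(S_{\overline K})$. So it comes from a character of $\Gal(\overline K/K)$.

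The origin of $E^\delta$ is a $K$-rational point in the boundary of $S_K$. A decomposition group $D$ at this point maps onto $\Gal(\overline K/K)$, so it suffices to prove that $\eta$ is trivial on $D$. The inertia subgroup of $D$ is procyclic and is generated by a loop around the origin, which acts as a twist $T^{\pm1}$. Its image $\tau\in G$ is unipotent, and $\tau\ne1$ by Lemma~\ref{lem:traces}, because $\chi_N\ne1$. An element $\sigma\in D$ normalizes the inertia group, so
\[
\rho(\sigma)\,\tau\,\rho(\sigma)^{-1}=\tau^n\qquad\text{for some }n\in\F_p^\times .
\]
In a basis in which $\tau$ is upper triangular, $\rho(\sigma)$ is therefore represented by an upper triangular matrix with the diagonal $(n,1)$. As $f$ is even, $n$ is a square in $\F_q$. Hence $\rho(\sigma)\in G$.

(iii) This follows from (ii) and Lemma~\ref{lem:rho}. For $p=2$ the group $\PGaL_2(q)$ is $\SL_2(q)\rtimes\langle\varphi\rangle$.
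\end{proof}

Thus $G_2$ is realized over the field $\Q(S_0)=\Q(s,x)$, and the fixed field of $G$ is $\Q(S)$. It remains to find rational curves on $S$ which carry the whole monodromy.

\section{The conic}\label{sec:conic}

\subsection{Restriction to a double section}

The next proposition replaces a given point of the twisted curve by a large multiple of it. The proof uses the real coordinates of a section, which are a standard tool in the study of torsion values \cite{Zannier}.

\begin{proposition}\label{prop:conic}
Let $x_0,w,h\in\Q[s]$ satisfy $F(x_0)=w^2h$. Assume that $h$ has a simple root $s_0\in\BB(\C)$ with $w(s_0)\ne0$, and let $Z$ be the curve $v^2=\delta h(s)$. Then there is a Galois extension of $\Q(s)$, regular over $\Q$, with group $G_2$, in which the fixed field of $G$ is $\Q(Z)$.
\end{proposition}

\begin{proof}
The point $(x,Y)=(x_0,\,wv/\delta)$ lies on the twist $\delta Y^2=F(x)$ of $E'$. Let $R_1\in E^\delta(\Q(Z))$ be its image under the twist of $\nu$. The involution $v\mapsto-v$ sends $R_1$ to $-R_1$.

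Let $z_0=(s_0,0)\in Z(\C)$. The function $v$ is a local parameter at $z_0$, so $wv/\delta$ has a simple zero there. Hence our point meets a section of order two of the twist of $E'$ transversally at $z_0$. The isogeny $2\nu$ is \'etale, so $2R_1$ meets the zero section of $E^\delta$ transversally at $z_0$. In particular $R_1$ is not a torsion point.

For $n\ge1$ let $Z_n\subset Z$ be the nonempty open set on which $s\in\BB$ and $2nR_1\notin E^\delta[2e]$. Let $\BB_n\subset\BB$ be its quotient by the involution. The point $2nR_1$ defines morphisms $Z_n\to S$ and $\BB_n\to S_0$ over $\Q$, and $Z_n\to\BB_n$ is the pullback of $S\to S_0$. Let $\rho_n$ be the pullback of $\rho$ to $\pi_1(\BB_n)$. By Theorem~\ref{thm:surface}(ii) it maps $\pi_1(Z_n)$ into $G$. We claim that it maps $\pi_1(Z_n(\C))$ onto $G$ when $n$ is large.

Over a small disc $\Delta\subset Z(\C)$ around $z_0$, write the fibers of $E^\delta$ as $\C/(\Z\omega_1(z)+\Z\omega_2(z))$ with holomorphic periods. Then $2R_1$ is the class of a holomorphic function $\ell(z)$ with $\ell(z_0)=0$ and $\ell'(z_0)\ne0$. Write
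\[
\ell=\ell_1\omega_1+\ell_2\omega_2,\qquad\boldsymbol\ell=(\ell_1,\ell_2)\colon\Delta\to\R^2 .
\]
The map $\boldsymbol\ell$ vanishes at $z_0$ and has an invertible differential there. After replacing $\Delta$ by a smaller neighborhood, it is a homeomorphism onto a round disc $\Delta_0$ with center $0$.

Put $L=\frac1{2e}\Z^2$. The real coordinates identify the pullback of $S$ to $\Delta$ with
\[
\Delta\times(\R^2\setminus L)/\Z^2 ,
\]
whose fundamental group is that of the fiber $S_{s_0}(\C)$. The section $2nR_1$ becomes $z\mapsto(z,n\boldsymbol\ell(z))$, and $n\boldsymbol\ell$ is a homeomorphism from $\Delta\cap Z_n(\C)$ onto $n\Delta_0\setminus L$. So the image of $\pi_1(\Delta\cap Z_n(\C))$ under $\rho_n$ is, up to conjugacy, the image of
\[
\pi_1(n\Delta_0\setminus L)\to\pi_1(\R^2\setminus L)=\Lambda_{s_0}\to G .
\]
The last map is surjective by Theorem~\ref{thm:surface}(i). The open sets $n\Delta_0\setminus L$ increase with $n$ and exhaust $\R^2\setminus L$. Since $G$ is finite, the composition is surjective for large $n$. This proves the claim.

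The curve $Z$ is geometrically irreducible, so $\pi_1(\BB_n(\C))$ has an element outside $\pi_1(Z_n)$. By Lemma~\ref{lem:rho} its image is not in $G$. Hence $\rho_n$ maps both the geometric and the arithmetic fundamental group of $\BB_n$ onto $G_2$, and the preimage of $G$ is $\pi_1(Z_n)$.
\end{proof}

\subsection{The rational points}

\begin{theorem}\label{thm:conics}
In each case of Table~\ref{tab:cases}, the groups $G_2$ and $G$ are regular over $\Q$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:conic} it is enough to find $x_0$ such that $Z$ is a conic with a rational point. For then $\Q(Z)=\Q(t)$, and the extension of the proposition has the group $G$ over this field.

Let $N=5$ and $x_0=-1$. By \eqref{eq:F} we have $F(x_0)=1-4(1+s)=-(4s+3)$. We take $w=1$ and $h=-(4s+3)$. The root $-3/4$ lies in $\BB$. The curve $Z$ is
\[
v^2=3(4s+3)\quad\text{for }m=15,\qquad v^2=4s+3\quad\text{for }m=20,
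\]
and in both cases $\Q(Z)=\Q(v)$.

Let $N=7$, so that $B=sC$. Put $r=s-C=2s-s^2$ and $x_0=Cr$. Then $x_0-B=-C^2$ and $(1-C)x_0-B=-C^2(1+r)$. Hence
\[
F(x_0)=C^4\bigl((1+r)^2-4r^2\bigr)=C^4(1-r)(1+3r)=C^4(s-1)^2(1+6s-3s^2).
\]
We take $w=C^2(s-1)$ and $h=1+6s-3s^2$. The roots of $h$ are quadratic irrationals. They are not $0$, $1$, or roots of the irreducible cubic $s^3-8s^2+5s+1$. So they lie in $\BB$, and $w$ does not vanish at them. The curve $Z$ is the conic
\[
v^2=9s^2-18s-3,
\]
which contains the point $(s,v)=(7/3,\,2)$.
\end{proof}

Points of infinite order on the curve with $N=7$ over a rational base are known from the search for elliptic curves of high rank with prescribed torsion; see \cite{Kulesz}. What we need in addition is that the base stays rational after the twist by $-3$.

\subsection{A second proof for \texorpdfstring{$N=5$}{N=5}}

For $N=5$ one can avoid Proposition~\ref{prop:conic} and the unspecified integer $n$. Let $S'$ be the preimage of $S$ in the twist $\delta Y^2=F(x)$ of $E'$. Geometrically $S'\to S$ is a connected cyclic \'etale cover of degree five. Since $G$ is perfect, Theorem~\ref{thm:surface} shows that the geometric and the arithmetic fundamental group of $S'$ both have the image $G$.

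The surface $S'$ is rational over $\Q$. Indeed, $F=(x+1)^2s^2-2x(3x+1)s+x^2(4x+1)$, and therefore
\[
(x+1)^2F=\bigl((x+1)^2s-x(3x+1)\bigr)^2+4x^5 .
\]
Put
\[
u_1=\frac{(x+1)^2s-x(3x+1)}{2x^2},\qquad u_2=\frac{(x+1)Y}{2x^2}.
\]
The equation $\delta Y^2=F$ becomes $x=\delta u_2^2-u_1^2$. Thus $x$, and then $s$ and $Y$, are rational functions of $u_1$ and $u_2$. So $G$ is the Galois group of an extension of $\Q(u_1,u_2)$ which is regular over $\Q$, and the criterion of Section~\ref{sec:proj} applies.

\section{The group \texorpdfstring{$\SL_2(32)$}{SL2(32)}}\label{sec:32}

In this section $k=\F_{2^{10}}$, the field generated over $\F_2$ by the eleventh roots of unity.

\subsection{Curves of genus two}

The Torelli group of a closed surface is the group of mapping classes which act trivially on its homology.

\begin{lemma}\label{lem:torelli}
Let $\pi$ be the fundamental group of a closed surface of genus two and $\chi\colon\pi\to k^\times$ a character of order $11$. Then $H(\chi)$ has dimension two, and the image of the Torelli group under $\rho_\chi$ contains a subgroup isomorphic to $\SL_2(32)$.
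\end{lemma}

\begin{proof}
Cut the surface along a nonseparating curve $c$. The result is a torus with two holes, and we choose a standard system $a,b,c$ for it. The mapping class group acts on the characters of order $11$ through its quotient $\operatorname{Sp}_4(\F_{11})$, and hence transitively. The Torelli group is normal in it. So we may assume that $\omega=\chi(c)\ne1$ and $\alpha=\chi(a)=\omega^2$.

As $\omega\ne1$, an annulus around $c$ has no cohomology with coefficients in $\chi$. By the Mayer--Vietoris sequence, restriction identifies $H(\chi)$ with the space of Lemma~\ref{lem:traces}. Each $T_j$ is a twist about a curve which bounds a torus with one hole. So it extends to a separating twist of the closed surface, which lies in the Torelli group and acts by $t_j$.

We have $\lambda=(\omega+\omega^{-1})^3$. The element $\omega+\omega^{-1}$ lies in $\F_{32}\setminus\F_2$, and cubing permutes this set. So $\F_2(\lambda)=\F_{32}$. Since $\alpha\ne\omega^{\pm1}$, Lemma~\ref{lem:generation} applies. Finally, $\SL_2(k)$ embeds in $\PGL_2(k)$.
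\end{proof}

\subsection{The Klein cubic}

Let $x_j$, $j\in\Z/11$, be coordinates on $\PP^{10}$. A vector $(v_1,\ldots,v_6)$ defines the eleven quadrics
\[
\sum_{i=0}^5v_{i+1}\,x_{j+i}\,x_{j-i},\qquad j\in\Z/11 .
\]
For a point $W$ of the Grassmannian $\operatorname{Gr}(2,6)$, let $A_W\subset\PP^{10}$ be the scheme cut out by the quadrics of all vectors in $W$. It is stable under the cyclic shift $\sigma$ of the coordinates and under $x_j\mapsto\zeta_{11}^jx_j$. Let $X\subset\operatorname{Gr}(2,6)$ be given in Pl\"ucker coordinates by
\begin{equation}\label{eq:X}
p_{23}=-p_{15},\quad p_{26}=p_{13},\quad p_{14}=-p_{35},\quad p_{16}=p_{45},\quad p_{46}=-p_{12}.
\end{equation}
We need the following result, which is proved over $\C$.

\begin{theorem}[{Gross and Popescu \cite[\S2]{GP}}]\label{thm:GP}
The variety $X$ is a smooth irreducible threefold. For general $W\in X(\C)$ the scheme $A_W$ is an abelian surface, embedded by a polarization of type $(1,11)$, and the two automorphisms above are the translations by generators of the kernel of the polarization. The map $W\mapsto A_W$ is birational from $X$ to the moduli space $\mathcal A_{11}^{\mathrm{lev}}$ of $(1,11)$-polarized abelian surfaces with canonical level structure.
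\end{theorem}

The variety $X$, the family $A_W$ and the shift $\sigma$ are visibly defined over $\Q$. Put $K=\Q(X)$.

\begin{lemma}\label{lem:unirational}
There is a field which is purely transcendental over $\Q$ and is a quadratic extension of a rational function field $K(w)$.
\end{lemma}

\begin{proof}
The equations \eqref{eq:X} are five alternating forms on $\Q^6$. Let $M_y$, $y\in\PP^4$, be their linear combinations. With a suitable numbering of the $y_i$, the Pfaffian of $M_y$ is $\sum_{i\in\Z/5}\pm y_i^2y_{i+1}$. It defines a smooth cubic threefold $\mathcal K$ over $\Q$, which is the Klein cubic.

By a classical construction, the lines $\PP(W)$ with $W\in X$ and the lines $\PP(\ker M_y)$ with $y\in\mathcal K$ sweep out the same quartic hypersurface in $\PP^5$, and a general point of this hypersurface lies on exactly one line of each family \cite[\S2]{Kuznetsov}. Both families are projectivized vector bundles defined over $\Q$. Hence $X\times\PP^1$ and $\mathcal K\times\PP^1$ are birational over $\Q$.

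The cubic contains the line $y_1=y_3=y_4=0$. The tangent lines to $\mathcal K$ at the points of this line form a $\PP^2$-bundle over it, which is rational over $\Q$. The third point of intersection with $\mathcal K$ defines a dominant rational map of degree two from this bundle to $\mathcal K$ \cite[Appendix~B]{CG}. Taking the product with $\PP^1$ gives the lemma.
\end{proof}

\begin{theorem}\label{thm:32}
The group $\SL_2(32)$ is regular over $\Q$.
\end{theorem}

\begin{proof}
\emph{The curve and the character.} Let $A$ be the generic member of the family $A_W$. It is a torsor under an abelian surface $A'$ over $K$, which carries a polarization of type $(1,11)$. The shift $\sigma$ is the translation by a point of $A'(K)$ of order $11$ in the kernel of the polarization. The subgroup generated by this point is cyclic and hence isotropic. So the quotient $J$ of $A'$ by it is principally polarized over $K$.

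By Theorem~\ref{thm:GP}, $J$ is a generic principally polarized abelian surface. Thus it is geometrically the Jacobian of a curve of genus two whose only nontrivial automorphism is the hyperelliptic involution $\iota$. By Torelli's theorem over an arbitrary field \cite[Appendix]{Lauter}, $J$ is the Jacobian of a curve $\mathcal C$ over $K$.

Let $\pi$ be the geometric fundamental group of $\mathcal C$. Its abelianization is that of $J$. The isogeny $A'\to J$ is a Galois cover with the constant group $\Z/11$, so it gives a character $\chi\colon\pi\to k^\times$ of order $11$ which is fixed by $\Gal(\overline K/K)$. We extend $\mathcal C$ to a smooth family over a dense open set $X^\circ\subset X$, and obtain from Section~\ref{sec:proj} a representation
\[
\rho\colon\pi_1(X^\circ)\to\PGL_2(k).
\]

\emph{The upper bound.} The involution $\iota$ commutes with the outer action, and $\chi\circ\iota=\chi^{-1}=\chi^{32}$. So $\rho_\chi(\iota)$ is a $\varphi^5$-semilinear involution in $\PGaL_2(k)$ which centralizes the image of $\rho$. By Lang's theorem it is conjugate to $\varphi^5$. Hence the image of $\rho$ lies in a conjugate of $\PGL_2(32)=\SL_2(32)$.

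\emph{The lower bound.} The space $\mathcal A_{11}^{\mathrm{lev}}$ is a quotient of the Siegel upper half space $\mathfrak H_2$ by an arithmetic group. We normalize the uniformization so that a point of $\mathfrak H_2$ is a period matrix of $J$. After shrinking $X^\circ$, we may identify $X^\circ(\C)$ with a Zariski open subset of $\mathcal A_{11}^{\mathrm{lev}}$, over which the uniformization is unramified and the curves have the automorphism group $\langle\iota\rangle$. Let $\mathfrak H^\circ\subset\mathfrak H_2$ be its preimage.

The complement in $\mathfrak H_2$ of the locus of products of elliptic curves is the Torelli space of genus two, and the monodromy of the universal curve identifies its fundamental group with the Torelli group \cite{Mess}. The set $\mathfrak H^\circ$ is the complement of a proper closed analytic subset in this space. So $\pi_1(\mathfrak H^\circ)$ maps onto the Torelli group.

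Over $\mathfrak H^\circ$, the universal curve and the pullback of $\mathcal C$ are locally isomorphic, by isomorphisms which are unique up to $\iota$. Hence their monodromies agree modulo $\iota$. For every $\theta$ in the Torelli group, one of $\theta$ and $\theta\iota$ is therefore the monodromy of a loop in $X^\circ(\C)$. It is $\theta$, because these loops fix $\chi$ and $\theta\iota$ does not. By Lemma~\ref{lem:torelli} the geometric image of $\rho$ contains a copy of $\SL_2(32)$.

Thus the geometric and the arithmetic image of $\rho$ are both $\SL_2(32)$. This remains true over $K(w)$. It also remains true over the quadratic extension of Lemma~\ref{lem:unirational}, since $\SL_2(32)$ has no subgroup of index two. The criterion of Section~\ref{sec:proj} completes the proof.
\end{proof}

\section{The main theorem}\label{sec:main}

\begin{theorem}\label{thm:main}
Each of the following groups is the Galois group of an extension of $\Q(t)$ which is regular over $\Q$:
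\begin{enumerate}[label=\textup{(\roman*)}]
\item $\SL_2(16)$, $\SL_2(32)$ and $\SL_2(64)$;
\item $\PSL_2(p^4)$, for every prime $p\equiv\pm2\pmod5$;
\item $\PSL_2(p^6)$, for every prime $p\equiv\pm2,\pm10\pmod{21}$;
\item $\SL_2(16)\rtimes\langle\varphi^2\rangle$ and $\SL_2(64)\rtimes\langle\varphi^3\rangle$.
\end{enumerate}
\end{theorem}

\begin{proof}
A prime $p\equiv\pm2\pmod5$ occurs in the first row of Table~\ref{tab:cases} if $p\ne3$, and in the second if $p\ne2$. The primes in (iii) are those of the third row. So (ii) and (iii) follow from Theorem~\ref{thm:conics}. For $p=2$ they give $\SL_2(16)$ and $\SL_2(64)$, and $\SL_2(32)$ is Theorem~\ref{thm:32}. The groups in (iv) are the groups $G_2$ for $p=2$, by Theorem~\ref{thm:surface}(iii), and they are regular by Theorem~\ref{thm:conics}.
\end{proof}

By Hilbert's irreducibility theorem, each of these groups is the Galois group of infinitely many linearly disjoint extensions of any given number field.

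\begin{corollary}
The group $\PSL_2(q)$ is regular over $\Q$ for every prime power $q$ with $4\le q<125$, with the possible exception of $q=27$.
\end{corollary}

\begin{proof}
The values $q=4$, $5$, $9$ give alternating groups, and $q=8$ is in \cite{MM}. For a prime $p$ with $7\le p<311$, and also for $p=5$, one of $2$, $3$, $5$, $7$ is a nonsquare modulo $p$. So the other primes and squares of primes are covered by the results listed in \cite[\S1.3]{Zywina}. The remaining values are $16$, $27$, $32$, $64$ and $81$, and Theorem~\ref{thm:main} gives all of them except $27$.
\end{proof}

\begin{remark}
We do not obtain $\PSL_2(27)$. For odd $p$, the proof of Theorem~\ref{thm:surface}(ii) needs every element of $\F_p$ to be a square in $\F_q$, and this fails when the exponent $f$ is odd.
\end{remark}

\section{Three branch points}\label{sec:three}

The group $\SL_2(8)$ can be realized with three branch points. For larger fields of characteristic two this is impossible, so the rigidity method with triples could not have given Theorem~\ref{thm:main}(i). We include the short argument, for which we claim no novelty; no other section depends on it.

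\begin{proposition}
Let $q=2^f$ with $f\ge4$. A Galois extension of $\Q(t)$ with group $\SL_2(q)$ which is regular over $\Q$ has at least four branch points.
\end{proposition}

\begin{proof}
With fewer than three branch points the group would be cyclic. Suppose that there are three, with branch cycles $g_1,g_2,g_3$ of product one. By the branch cycle argument \cite[Lemma~2.8]{Voelklein}, the multiset of their classes is stable under $g\mapsto g^n$ for every $n$ prime to the group order. Take $n$ odd with $n\equiv2\pmod{q^2-1}$. Then $\tr(g^n)=\tr(g)^2$ for all $g\in\SL_2(q)$. So $\varphi$ permutes the three traces, and they lie together in $\F_4$ or in $\F_8$.

The trace of a word in $g_1$ and $g_2$ is a polynomial with integer coefficients in $\tr g_1$, $\tr g_2$ and $\tr(g_1g_2)=\tr g_3$. Hence the elements of $\langle g_1,g_2\rangle$ have at most eight different traces. But this group is $\SL_2(q)$, in which all $q\ge16$ traces occur.
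\end{proof}

\end{document}
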